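\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}
\usepackage{mathptmx}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\Oc{{\mathcal O}}
\def\Fc{{\mathcal F}}
\def\Pc{{\mathcal P}}
\def\Qc{{\mathcal Q}}
\def\Yc{{\mathcal Y}}
\def\pp{{\mathfrak p}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Higher Castelnuovo bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
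Eisenbud and Harris conjectured a refinement of the Castelnuovo bound: a curve of degree $d\geq 2r+2\alpha-1$ in $\PP^r$ whose genus exceeds an explicit number $\pi_\alpha(d,r)$ lies on a surface of degree at most $r-2+\alpha$. This was known for $\alpha\leq 2$ and for degrees exponential in $r$. We prove the conjecture whenever $r\geq 10\alpha$. For the other values $\alpha\leq r-3$, we prove it for $d\geq 128r^2/(r-\alpha-2)$. Both results come from a theorem on $h$-vectors of Cohen--Macaulay domains. As an application, we show that a spanning lattice polytope which is close to being Castelnuovo is a projection of a lattice polytope of small volume.
\end{abstract}

\maketitle

\section{Introduction}
We work over an algebraically closed field $k$ of characteristic zero. Curves, surfaces and varieties are integral.
Let $C\subset\PP^r$ be a nondegenerate curve of degree $d$ and arithmetic genus $g(C)$.
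For $0\leq\alpha\leq r-2$ and $d\geq r+\alpha$, write
\[
d-1=q(r-1+\alpha)+\varepsilon,\qquad 0\leq\varepsilon<r-1+\alpha,
\]
and define
\[
\pi_\alpha(d,r)=\binom q2(r-1+\alpha)+q(\varepsilon+\alpha)+\mu,\qquad
\mu=\max\left\{0,\left\lfloor\frac{\varepsilon+\alpha-r+2}{2}\right\rfloor\right\}.
\]
The Castelnuovo bound is the inequality $g(C)\leq\pi_0(d,r)$. Curves of degree $d\geq 2r+1$ attaining it lie on surfaces of the minimal degree $r-1$. Higher Castelnuovo theory asks whether a genus close to the maximum still forces a surface of small degree. Its central conjecture is the following; see also \cite{EGH,Petrakiev}.

\begin{Conjecture}[{Eisenbud--Harris \cite[Chapter 3]{Harris82}}]
\label{conj}
Let $\alpha\geq1$ and $d\geq 2r+2\alpha-1$. If $g(C)>\pi_\alpha(d,r)$, then $C$ lies on a surface of degree at most $r-2+\alpha$.
\end{Conjecture}

Values of $\alpha$ very close to $r$ have to be excluded (Example \ref{ex}). To our knowledge, the general results so far are these.

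\begin{Theorem}[{\cite{Harris82,Petrakiev}}]
Conjecture \ref{conj} holds for $\alpha=1$. For $r\geq8$, it also holds if $\alpha=2$ or $d\geq 2^{r+1}$.
\end{Theorem}

Earlier work on the case $\alpha=2$ is in \cite{Ciliberto}. Conjecture \ref{conj} also led to the Eisenbud--Green--Harris conjecture on ideals containing a regular sequence \cite{EGH}. A proof of the latter in characteristic zero was announced in \cite{OpenAI}; we do not use it.

Our main theorem settles Conjecture \ref{conj} for every $\alpha$ in a range which is linear in $r$.

\begin{Theorem}
\label{main}
Let $\alpha\geq1$, $r\geq10\alpha$ and $d\geq r+\alpha$. If $g(C)>\pi_\alpha(d,r)$, then $C$ lies on a surface of degree at most $r-2+\alpha$.
\end{Theorem}

For larger $\alpha$ we replace the exponential condition on $d$ by one which is at most quadratic in $r$, and linear in $r$ when $\alpha/r$ stays away from $1$.

\begin{Theorem}
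\label{thm:large}
Conjecture \ref{conj} holds if $\alpha\leq r-3$ and $d\geq128r^2/(r-\alpha-2)$.
\end{Theorem}

The constants are not optimized, and we do not settle the cases which these two theorems leave out.

Both theorems follow from a statement in arbitrary dimension. Let $R$ be a finitely generated graded Cohen--Macaulay domain of dimension $n+1\geq2$ with $R_0=k$. Let $\Sigma\subset R_1$ be a subspace of dimension $n+r$ such that $R$ is finite over $k[\Sigma]$ and has the same field of fractions. Then $X=\Proj k[\Sigma]\subset\PP^{n+r-1}$ is a variety of dimension $n$. The \textit{$h$-vector} $(h_0,\ldots,h_s)$ of $R$, with $h_s\neq0$, is defined by
\[
\sum_{j\geq0}(\dim R_j)z^j=\frac{h_0+h_1z+\cdots+h_sz^s}{(1-z)^{n+1}}.
\]
We put $u_j=\sum_{i>j}h_i$. One has $h_j\geq r-1$ for $1\leq j<s$ (see \cite{HKN}, or Section 4). The next theorem describes what happens when one of these inequalities is nearly an equality.

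\begin{Theorem}
\label{thm:h}
Let $2\leq j<s$ and $m=h_j-(r-1)$. Assume that one of the following holds:
\begin{enumerate}[{\rm (a)}]
\item $r\geq10m+6$ and $u_j\geq m+2$;
\item $r\geq m+3$, and both $h_0+\cdots+h_{j-1}$ and $u_j$ are at least $3r+7m$.
\end{enumerate}
Then $X$ lies on a variety of dimension $n+1$ and degree at most $h_j$.
\end{Theorem}

The case $m=0$ goes back to Castelnuovo, and was studied for standard graded domains by Yanagawa \cite{Yanagawa}. It is also the case of the Castelnuovo polytopes, which Tsuchiya \cite{Tsuchiya} characterized by their $h^*$-vectors.

The proof views a generic linear section of $X$ as a field extension $F/K$ and studies subspaces of $F$ with a small product. This point of view, and its analogy with the theorems of Vosper and Freiman on sumsets, appears in \cite{BCZ,BSZ}. We pass to extremal subspaces, in the spirit of Hamidoune's isoperimetric method \cite{Hamidoune}. The key step is Lemma \ref{lem:regular}, a tangent space computation for a determinantal locus. It shows that the dimensions of the iterated products of an extremal pair grow at most linearly. Exactly linear growth then produces a curve, by an argument of the kind used in \cite{BS,CF}.

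Section 2 collects facts on products of vector spaces, and Section 3 constructs the curve. Theorems \ref{main}, \ref{thm:large} and \ref{thm:h} are proved in Section 4. In Section 5 we apply Theorem \ref{thm:h} to lattice polytopes (Theorem \ref{thm:application}).

\section{Products of vector spaces}
We write $|U|$ for the dimension of a vector space $U$, and $\PP(U)=\Proj\Sym U$. For subspaces $U,V$ of a commutative algebra, $UV$ is the span of the products, and
\[
\delta(U,V)=|UV|-|U|-|V|+1.
\]
A subspace $U\subset k^e$ is \textit{uniform} if any $|U|$ coordinates are linearly independent on $U$. We first recall Castelnuovo's argument, in the form used in \cite{MZ}.

\begin{Lemma}
\label{lem:cd}
Let $U,V\subset k^e$ be nonzero subspaces. If $U$ is uniform and no coordinate vanishes on $V$, then $|UV|\geq\min\{e,|U|+|V|-1\}$.
\end{Lemma}
\begin{proof}
Put $b=|V|$. We may assume that the first $b$ coordinates are independent on $V$. Let $v_1,\ldots,v_b$ be the dual basis. It suffices to find, for each $i\leq\min\{e,|U|+b-1\}$, a product whose first nonzero coordinate is the $i$-th. For $i\leq b$ take $uv_i$ with $u(i)\neq0$. For $i>b$ choose $l$ with $v_l(i)\neq0$, and take $uv_l$, where $u$ vanishes at $l,b+1,\ldots,i-1$ but not at $i$.
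\end{proof}

The next lemma is a function field form of Freiman's $3k-4$ theorem (cf. \cite{BCZ}).

\begin{Lemma}
\label{lem:ff}
Let $Z$ be a variety over an algebraically closed field of characteristic zero. Let $U,V$ be finite-dimensional spaces of rational functions on $Z$ with $\delta(U,V)\leq m$, where $m\geq0$.
\begin{enumerate}[{\rm (1)}]
\item If $|U|,|V|\geq m+3$, then the image of $Z$ in $\PP(U)\times\PP(V)$ has dimension at most one.
\item If $Z$ is a curve, $|U|\geq m+3$ and $|V|\geq m+2$, then the image of $Z$ in $\PP(U)$ has degree at most $|U|-1+m$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) We may assume that $1\in U\cap V$. Suppose that $z_1,z_2\in U\cup V$ are algebraically independent. After subtracting constants, they are part of a regular system of parameters at a general point of $Z$. Expand functions there in power series, and let $I$ and $J$ be the sets of lowest exponents of the nonzero elements of $U$ and $V$ for a monomial order. Then $\#I=|U|$, $\#J=|V|$ and $\#(I+J)\leq|UV|$. Moreover, $I+J$ is not contained in a line. Ruzsa's inequality \cite{Ruzsa}, applied after a generic projection to a plane, states that in this situation
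\[
\#(I+J)\geq\#I+\#J+\min\{\#I,\#J\}-3.
\]
Hence $\delta(U,V)\geq m+1$, a contradiction.

(2) Regard $U$ and $V$ as basepoint free linear systems on the smooth projective model of $Z$. Let $e$ be the degree of the image, and put $b=\min\{|V|,|U|-1\}\geq m+2$. Choose $b$ general points and a general $\theta\in U$ vanishing at them. Then $\theta$ is a general element of $U$. By the general position theorem \cite[Chapter III]{ACGH}, it cuts the image in $e$ points in linearly general position. Choose one preimage of each, including our $b$ points. On this set $U$ restricts to a uniform space of dimension $|U|-1$. The restriction of $V$ has dimension at least $b$ and no common zero, and $\theta V$ restricts to zero. By Lemma \ref{lem:cd},
\[
|U|-1+m\geq|UV|-|V|\geq\min\{e,|U|-2+b\}.
\]
Since $|U|-2+b\geq|U|+m$, the assertion follows.
\end{proof}

In the rest of this section and in Section 3, $K$ is a field of characteristic zero and $F/K$ is a \textit{symmetric} extension of degree $d$. This means that the Galois group of its normal closure is the full symmetric group $\mathfrak S_d$. Subspaces of $F$ are $K$-subspaces, and $U^\perp$ is the orthogonal complement for the trace form. The Galois group permutes the coordinates of $F\otimes\overline K=\overline K^{\,d}$ arbitrarily. Hence every element of $F\setminus K$ has $d$ distinct coordinates, and every subspace of $F$ becomes uniform over $\overline K$. By Lemma \ref{lem:cd},
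\begin{equation}
\label{eq:cd}
\delta(U,V)\geq0\quad\text{for all nonzero $U,V\subset F$ with $UV\neq F$.}
\end{equation}

A \textit{model} is a smooth, projective, geometrically integral curve $B$ over $K$, together with a closed point $\pp$ whose residue field is $F$. Let $g$ be its genus and $\ev\colon\Oc_{B,\pp}\to F$ the evaluation map. For a divisor $\Delta$ whose support avoids $\pp$, let $L(\Delta)$ be its Riemann--Roch space and $\overline L(\Delta)=\ev L(\Delta)$. All divisors in this notation are understood to avoid $\pp$.

We say that $U\subset F$ \textit{has degree at most $e$} if $U\subset\overline L(\Delta)$ for some $\Delta$ with $\deg\Delta\leq e$. This does not change when $U$ is multiplied by an element of $F^\times$. If $\deg\Delta<d$, then $\ev$ is injective on $L(\Delta)$, so $U$ has a unique \textit{lift} $\widetilde U\subset L(\Delta)$. For the same reason:
\begin{equation}
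\label{eq:faithful}
\begin{array}{l}
\text{if $U$ and $V$ have degrees at most $e$ and $e'$, and $e+e'<d$,}\\
\text{then $\ev\colon\widetilde U\widetilde V\to UV$ is an isomorphism.}
\end{array}
\end{equation}
Choose a differential $\omega$ with a simple pole of residue $1$ at $\pp$, and put $\Omega=\dv(\omega)+\pp$. Then $\deg\Omega=2g-2+d$. The residue theorem and Riemann--Roch give
\begin{equation}
\label{eq:dual}
\overline L(\Delta)^\perp=\overline L(\Omega-\Delta).
\end{equation}

We now give three criteria for a subspace to have small degree.

\begin{Lemma}
\label{lem:linear}
Let $U\subset F$ and $\deg\Delta+3b<d$. Suppose that each $u\in U$ lies in $\overline L(\Delta+E_u)$ for some effective divisor $E_u$ of degree at most $b$. Then $U$ has degree at most $\deg\Delta+b$.
\end{Lemma}
\begin{proof}
Evaluation is injective on $L(\Delta+E+E'+E'')$ whenever $E,E',E''$ have degree at most $b$. Hence the lifts of the elements of $U$ are unique and form a vector space. As $K$ is infinite, the divisor $E_u$ of a general $u$ serves for all of them.
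\end{proof}

\begin{Lemma}
\label{lem:small}
Let $Q\subset\overline L(\Delta)$ with $\deg\Delta=|Q|-1+c$, and let $W$ be a nonzero subspace with $|WQ|\leq|Q|+\kappa$. Assume that
\[
|Q|\geq\kappa+2,\qquad d\geq|Q|+\kappa+2c+1,\qquad d>3(\kappa+c).
\]
Then $W$ has degree at most $\kappa+c$.
\end{Lemma}
\begin{proof}
We may assume that $1\in W$. For $f\in W$, the space $Q_f=\{t\in Q:ft\in Q\}$ has dimension at least $|Q|-\kappa$. Let $E_f$ be the base divisor of $\widetilde Q_f\subset L(\Delta)$. It avoids $\pp$. Since $|Q_f|\leq\deg(\Delta-E_f)+1$, one has $\deg E_f\leq\kappa+c$.

Green's $H^0$-lemma \cite[Theorem 4.e.1]{Green} states that for a basepoint free subspace $V\subset H^0(\mathcal L)$ on a smooth curve, the map $V\otimes H^0(\mathcal M)\to H^0(\mathcal L\otimes\mathcal M)$ is surjective if $h^1(\mathcal M\otimes\mathcal L^{-1})\leq|V|-2$. By Serre duality and our assumptions,
\[
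h^1(\Omega-2\Delta+E_f)\leq\max\{0,2\deg\Delta-d+1\}\leq|Q|-\kappa-2.
\]
Hence $\widetilde Q_f\,L(\Omega-\Delta)=L(\Omega-E_f)$. Since $fQ_f\subset\overline L(\Delta)$, it follows from \eqref{eq:dual} that $f$ is orthogonal to $\overline L(\Omega-E_f)$. Thus $f\in\overline L(E_f)$, and Lemma \ref{lem:linear} applies.
\end{proof}

\begin{Lemma}
\label{lem:third}
Let $W\subset\overline L(E)$ and $Q\subset\overline L(\Delta)$, where $2g-2+2\deg E<\deg\Delta<d$. If the codimension of $Q$ in $\overline L(\Delta)$ is less than $|W|$, then $(WQ)^\perp$ has degree at most $2g-2+d-\deg\Delta$.
\end{Lemma}
\begin{proof}
Let $t\in(WQ)^\perp$. The bilinear form $(w,z)\mapsto\tr(twz)$ on $W\times\overline L(\Delta)$ vanishes on $W\times Q$, so its rank is less than $|W|$. Hence $tw\in\overline L(\Omega-\Delta)$ for some nonzero $w\in W$. Let $\widetilde w\in L(E)$ lift $w$. The divisor $E_t=\dv(\widetilde w)+E$ is effective of degree $\deg E$ and avoids $\pp$, and $t\in\overline L(\Omega-\Delta-E+E_t)$. Now apply Lemma \ref{lem:linear} to the divisor $\Omega-\Delta-E$, with $b=\deg E$.
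\end{proof}

\section{Construction of a curve}
A \textit{trio} is a triple $(W,P,Q)$ of nonzero subspaces of $F$ with $\tr(WPQ)=0$. Its \textit{defect} is
\[
m=d+1-|W|-|P|-|Q|.
\]
By \eqref{eq:cd} we have $0\leq\delta(W,P)\leq m$, and $\delta(W,P)=m$ if and only if $WP=Q^\perp$. We put $\kappa=|W|-1+m$, so that $d=|P|+|Q|+\kappa$.

Throughout this section we allow $K$ to be replaced by a purely transcendental extension $K(z_1,\ldots,z_l)$, and $F$ by $F(z_1,\ldots,z_l)$. This preserves all dimensions and the Galois group. Our goal is the following.

\begin{Theorem}
\label{thm:trio}
Let $(W,P,Q)$ be a trio of defect $m$ such that
\[
|W|\geq m+2\qquad\text{and}\qquad|P|,|Q|\geq3|W|+7m.
\]
Then there is a model of genus at most $m$ on which $W$, $P$ and $Q$ have degrees at most $\kappa+m$, $|P|-1+m$ and $|Q|-1+m$, respectively.
\end{Theorem}

Call a pair of subspaces $(W,P)$ \textit{regular} if $W^2P=\theta_1WP+\theta_2WP$ for some, and hence for general, $\theta_1,\theta_2\in W$. The two summands both contain $\theta_1\theta_2P$. Therefore a regular pair satisfies
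\begin{equation}
\label{eq:concave}
|W^2P|-|WP|\leq|WP|-|P|,\quad\text{that is,}\quad\delta(W,WP)\leq\delta(W,P).
\end{equation}

\begin{Lemma}
\label{lem:regular}
Let $2\leq|W|\leq|P|$. Then there are subspaces $W'\subset W$ and $P'\subset P$ of the same codimension $\rho\geq0$ such that $|W'|\geq2$, the pair $(W',P')$ is regular, and
\[
\delta(W',P')\leq\delta(W,P)-\rho.
\]
\end{Lemma}
\begin{proof}
Suppose that $(W,P)$ is not regular. By induction on $|W|$, it suffices to find subspaces of the same codimension $\rho\geq1$ with $|W'|\geq2$ and $|W'P'|\leq|WP|-3\rho$.

Let $\theta_1,\theta_2,\sigma$ be elements of $W$ whose coordinates in a basis are independent indeterminates. Let $K'$ be generated over $K$ by the coordinates of $\theta_1$ and $\theta_2$, and let $K''$ be generated over $K'$ by those of $\sigma$. We extend all spaces to $K''$. There is a nonzero linear form $\xi$ on $W^2P$, defined over $K'$, which vanishes on $\theta_1WP+\theta_2WP$. For $w\in W$ define a linear form on $WP$ by $\xi_w(z)=\xi(wz)$. Put
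\[
\Xi=\{\xi_w:w\in W\},\qquad\eta=\xi_\sigma\neq0.
\]
Let $\rho\geq1$ be the rank of the bilinear form $(w,t)\mapsto\eta(wt)$ on $W\times P$, and let $W'$ and $P'$ be its left and right kernels. Both have codimension $\rho$, and $\theta_1,\theta_2\in W'$. Since $\eta(wt)=\xi_w(\sigma t)$, the kernel of $w\mapsto\xi_w$ is contained in $W'$. Hence $|\Xi|\geq\rho$.

Let $A$ be the space of linear forms on $WP$ which vanish on $W'P'$. We show that $|A|\geq3\rho$. A derivation $\partial$ of $K''$ over $K$ acts on our spaces and their duals through the coefficients. For $w\in W'$ and $t\in P'$, differentiating $\eta(wt)=0$ gives
\[
(\partial\eta)(wt)=-\eta((\partial w)t)-\eta(w\,\partial t)=0.
\]
Thus $\partial\eta\in A$. Taking derivatives in the coordinates of $\sigma$, we obtain $\Xi\subset A$. Now consider the linear map
\[
\Phi\colon A\to P^*\oplus P^*,\qquad\zeta\mapsto\bigl(\zeta(\theta_1\,\cdot\,),\zeta(\theta_2\,\cdot\,)\bigr).
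\]
Its kernel contains $\Xi$. Let $a\in W$ be defined over $K$, and take $\partial$ with $\partial\theta_1=a$ and $\partial\theta_2=\partial\sigma=0$. Differentiating $\eta(\theta_it)=0$ for $t\in P$ defined over $K$, we find $\Phi(\partial\eta)=(-\eta(a\,\cdot\,),0)$. As $a$ varies, these elements span a space of dimension $\rho$. The same holds for the second summand, so $\Phi$ has rank at least $2\rho$. Therefore $|A|\geq2\rho+|\Xi|\geq3\rho$.
\end{proof}

Next, we show that linear growth over two steps produces a curve.

\begin{Lemma}
\label{lem:flat}
Let $m\geq0$, $|W|\geq m+2$, $\kappa=|W|-1+m$ and $|P|\geq\kappa+2$. Suppose that $1,x\in W$, that $WP=P+xP$ has dimension $|P|+\kappa$, and that $W^2P=P+xP+x^2P$ has dimension $|P|+2\kappa$. Then there is a model of genus at most $m$ on which $P$ has degree at most $|P|-1+m$.
\end{Lemma}
\begin{proof}
Note that $x\notin K$. The space $P_1=P\cap x^{-1}P$ has dimension $|P|-\kappa$. Let $N$ be the graded $K[y_0,y_1]$-module generated by $P$ in degree $0$, with the relations
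\[
y_1\otimes t-y_0\otimes xt\qquad(t\in P_1).
\]
The coordinates of $x$ are distinct, and no element of $P\otimes\overline K$ has exactly one nonzero coordinate. Hence the matrix of relations is injective at every point of $\PP^1$. It follows that $N$ defines a vector bundle of rank $\kappa$ on $\PP^1$, and that $|N_j|=|P|+j\kappa$. The substitution $y_0=1$, $y_1=x$ gives maps $N_j\to F$. By our assumptions they identify $N_j$ with $W^jP$ for $j=0,1,2$.

Multiplication by $w\in W$ is thus a map $N_0\to N_1$. It sends each relation to an element of $N_2$ whose image in $F$ is zero. So it extends to an endomorphism of $N$ of degree one. Any two of these endomorphisms commute, because their commutator sends $N_0$ to elements of $N_2$ whose image in $F$ is zero. Hence $N$ is a graded $\Sym W$-module, on which $1$ and $x$ act as $y_0$ and $y_1$. The associated sheaf $\Fc$ on $\PP(W)$ is pure of dimension one and has degree $\kappa$, because its direct image on $\PP^1$ is the above vector bundle. The inclusion $W\subset F$ defines a closed point $\pp\in\PP(W)$ with residue field $F$, and $\Fc$ maps onto this residue field. Over $\overline K$ the point $\pp$ becomes a set $\Gamma$ of $d$ points spanning $\PP(W)$.

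Let $Z$ be an irreducible component of the support of $\Fc$ over $\overline K$ which meets $\Gamma$. There are at most $\kappa<d$ components, so the stabilizer of $Z$ in the Galois group has index less than $d$. A subgroup of $\mathfrak S_d$ of index less than $d$ is transitive. Hence $Z\supset\Gamma$, and so $\deg Z\geq|W|-1$. Since $\kappa<2(|W|-1)$, the component $Z$ is the only one meeting $\Gamma$, and $\Fc$ has multiplicity one along it. In particular $Z$ is defined over $K$. By the Castelnuovo bound its arithmetic genus is at most $\deg Z-|W|+1\leq m$. As $m<d$ and the points of $\Gamma$ are conjugate, $Z$ is smooth at $\pp$. Its normalization $B$ is therefore a model of genus at most $m$.

By purity, $\Fc_\pp$ is a free $\Oc_{B,\pp}$-module of rank one. Choose a generator whose image in $F$ is $1$. Then $N_0$ gives a subspace $\widetilde P\subset\Oc_{B,\pp}$ mapping isomorphically onto $P$, and the affine coordinates of $\PP(W)$ give a subspace $\widetilde W$ mapping isomorphically onto $W$. Moreover,
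\[
|\widetilde W\widetilde P|\leq|N_1|=|P|+\kappa<2|P|.
\]
Hence $w\widetilde P\cap\widetilde P\neq0$ for each nonzero $w\in\widetilde W$. Since $\widetilde W$ generates $K(B)$, the space $\widetilde P$ maps $B$ birationally onto its image. Lemma \ref{lem:ff} (2) with $U=\widetilde P$ and $V=\widetilde W$ gives the bound on the degree.
\end{proof}

We now show that a rough bound for one member of a trio is enough.

\begin{Proposition}
\label{prop:extend}
Let $(W,P,Q)$ satisfy the assumptions of Theorem \ref{thm:trio}. Suppose that on some model of genus $g\leq m$, one of $P$ and $Q$ has degree at most its dimension plus $\max\{5m,\kappa+m\}-1$. Then the conclusion of Theorem \ref{thm:trio} holds for this model.
\end{Proposition}
\begin{proof}
Say $Q\subset\overline L(\Delta)$, where $\deg\Delta=|Q|-1+c$ and $c\leq\max\{5m,\kappa+m\}$. Our assumptions imply
\[
|P|,|Q|\geq\max\{2c+1,\kappa+2\}\qquad\text{and}\qquad|P|+|Q|>2\kappa+3c.
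\]
By Lemma \ref{lem:small}, $W$ has degree at most $\kappa+c$. Since $\kappa+c+\deg\Delta<d$, we obtain $\delta(\widetilde Q,\widetilde W)\leq m$ from \eqref{eq:faithful}. The map defined by $\widetilde Q$ is birational onto its image, because $\deg\Delta<2(|Q|-1)$. Hence $Q$ has degree at most $|Q|-1+m$ by Lemma \ref{lem:ff} (2). We may therefore assume that $c\leq m$, and then $W$ has degree at most $\kappa+m$.

Now $\deg\Delta\geq|Q|-1>2g-2+2(\kappa+m)$. In particular $\Delta$ is nonspecial, and $Q$ has codimension $c-g$ in $\overline L(\Delta)$. Thus $0\leq c-g<|W|$. By Lemma \ref{lem:third}, the space $P\subset(WQ)^\perp$ has degree at most
\[
2g-2+d-\deg\Delta=|P|-1+\kappa+2g-c\leq|P|-1+\kappa+m.
\]
So the first paragraph applies to $P$ as well, and $P$ has degree at most $|P|-1+m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trio}]
We use induction on $m$. By a \textit{reduction} we mean a trio $(W',P',(W'P')^\perp)$ of defect $m'<m$ such that
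\[
W'\subset W,\quad P'\subset P,\quad|W|-|W'|\leq m-m',\quad|P|-|P'|\leq3(m-m'),
\]
or such a trio with the roles of $P$ and $Q$ exchanged.

First, assume that a reduction exists, say of the first kind. Since $(W'P')^\perp\supset Q$, it satisfies the assumptions of the theorem. By induction, there is a model of genus at most $m'$ on which $(W'P')^\perp$, and hence $Q$, has degree at most
\[
d-|W'|-|P'|\leq|Q|-1+m+4(m-m')\leq|Q|-1+5m.
\]
Proposition \ref{prop:extend} finishes this case.

Next, assume that there is no reduction. Then $WP=Q^\perp$ and $WQ=P^\perp$. By Lemma \ref{lem:regular}, the pairs $(W,P)$ and $(W,Q)$ are regular. We claim that
\begin{equation}
\label{eq:flat}
|W^2P|-|WP|=|W^2Q|-|WQ|=\kappa.
\end{equation}
By \eqref{eq:concave} and symmetry, it suffices to exclude $|W^2P|-|WP|<\kappa$. Suppose that this holds, and put $Q^-=(W^2P)^\perp$. Then $WQ^-\subset Q$ and $|Q^-|>|Q|-\kappa\geq|W|$. Hence $\delta(W,Q^-)<m$. Lemma \ref{lem:regular} gives a regular pair $(W',Q'')$ of subspaces of codimension $\rho$ in $W$ and $Q^-$ with
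\[
m'':=\delta(W',Q'')<m-\rho.
\]
Put $Q'=W'Q''\subset Q$ and $m'=\delta(W',Q')$. Then $m'\leq m''$ by \eqref{eq:concave}, so $\rho\leq m-m'$. Moreover,
\[
|Q'|=|Q^-|+|W|-2\rho-1+m''\geq|Q|-(m-m'')-2\rho\geq|Q|-3(m-m').
\]
Thus $W'$ and $Q'$ define a reduction, a contradiction. This proves \eqref{eq:flat}.

Choose general $\theta_1,\theta_2\in W$. Replacing $W$ by $\theta_1^{-1}W$ and $Q$ by $\theta_1Q$, we may assume that $\theta_1=1$. Put $x=\theta_2$. Then $W^2Q=WQ+xWQ$. By \eqref{eq:flat}, the space $WQ\cap xWQ$ has dimension $|Q|$, so it equals $xQ$. Taking orthogonal complements, we obtain $P+x^{-1}P=x^{-1}WP$. Hence $WP=P+xP$, and by regularity $W^2P=P+xP+x^2P$. Now Lemma \ref{lem:flat} and Proposition \ref{prop:extend} complete the proof.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{thm:large} and \ref{thm:h}}
Let $R$, $\Sigma$ and $X$ be as in the introduction, and let $d=\sum_ih_i$ be the degree of $X$. Let $\theta_1,\ldots,\theta_n$ be elements of $\Sigma$ with indeterminate coordinates, and let $K$ be the field generated by these coordinates. They define the generic linear space $\Lambda$ of codimension $n$. Then $\Gamma=X\cap\Lambda$ is $\Spec F$ for a field extension $F/K$ of degree $d$. This extension is symmetric by Harris's monodromy theorem \cite{Harris80}, \cite[Chapter III]{ACGH}, applied to a generic curve section of $X$.

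The ring $A=(R\otimes K)/(\theta_1,\ldots,\theta_n)$ is Cohen--Macaulay of dimension one, and $\Proj A=\Gamma$. Dividing $A_j$ by $\ell^j$ for a fixed nonzero $\ell\in\Sigma$ identifies it with a subspace $T_j\subset F$ of dimension
\[
|T_j|=h_0+\cdots+h_j=d-u_j.
\]
Let $S\subset T_1$ be the image of $\Sigma\otimes K$. Then $1\in S$, $|S|=r$ and $ST_{j-1}\subset T_j$. For $2\leq j<s$, the triple $(S,T_{j-1},T_j^\perp)$ is a trio of defect $h_j-(r-1)$. In particular $h_j\geq r-1$ for $1\leq j<s$.

\begin{proof}[Proof of Theorem \ref{thm:h}]
Put $T=T_{j-1}$. Let $\mathcal H\subset\PP(S)\times\PP(T)$ be the zero set of the kernel of $S\otimes T\to T_j$. It contains $\Gamma$. We first show that, over an extension of $K$, it contains a curve which meets $\Gamma$ and is not contracted by the projection to $\PP(S)$.

In case (a), adjoin to $K$ the coordinates of $a=u_j-m-2$ of the $d$ geometric points of $\Gamma$, and call the resulting field $K_1$. Then $F\otimes K_1=K_1^a\times F_1$, where $F_1/K_1$ is symmetric of degree $d-a$. Let $W\subset F_1$ consist of the elements of $T_j^\perp\otimes K_1$ which vanish at these $a$ points. By uniformity $|W|=m+2$, and $S\otimes K_1$ and $T\otimes K_1$ project injectively to $F_1$. We obtain a trio $(W,S,T)$ in $F_1$ of defect $m$, with $|T|\geq|S|\geq10m+6=3|W|+7m$. Theorem \ref{thm:trio} gives a model $B$ on which the degrees of $S$ and $T$ have sum at most $|S|+|T|-2+2m<d-a$.

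In case (b), apply Theorem \ref{thm:trio} to $(S,T,T_j^\perp)$. It gives a model $B$ on which the degrees of $S$ and $T$ have sum at most $\kappa+|T|-1+2m<d$.

In both cases \eqref{eq:faithful} shows that the lifts of $S$ and $T$ map $B$ into $\mathcal H$. The image is the required curve.

Now let $\Yc\subset\PP(\Sigma)\times\PP(R_{j-1})$ be the zero set of the kernel of $\Sigma\otimes R_{j-1}\to R_j$. It is defined over $k$ and contains the image of $\Proj R$. We claim that the preimage of $\Lambda$ in $\Yc$ is $\mathcal H$. Clearly it contains $\mathcal H$. Conversely, let $(\varphi,\tau)\in\Yc$ with $\varphi(\theta_i)=0$ for all $i$. For $v\in R_{j-2}$ and $z\in\Sigma$, the relation $z\otimes\theta_iv-\theta_i\otimes zv$ gives $\varphi(z)\tau(\theta_iv)=0$. So $\tau$ is a linear form on $T$. Every relation in $S\otimes T$ lifts to a tensor whose product is $\sum_i\theta_iv_i$ with $v_i\in R_{j-1}\otimes K$. Subtracting $\sum_i\theta_i\otimes v_i$, we see that $(\varphi,\tau)$ satisfies this relation. This proves the claim.

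Let $\Yc_1$ be an irreducible component of $\Yc$ containing the image of $B$, and let $Y$ be its projection to $\PP(\Sigma)$. Each point of $\Gamma$ lies over the generic point of $\Proj R$. Hence $\Yc_1$ contains the image of $\Proj R$, and $Y\supset X$. Since $Y\cap\Lambda$ contains a curve, $\dim Y\geq n+1$. By Bertini's theorem \cite[Theorem 1.1]{FL}, the preimage $Z$ of $\Lambda$ in $\Yc_1$ is geometrically irreducible.

We have $\Gamma\subset Z\subset\mathcal H$. So $S$ and $T$ give spaces of rational functions on $Z$ of dimensions $r$ and $|T|$, whose product has dimension at most $|T_j|=r+|T|-1+m$. In both cases $|T|\geq r\geq m+3$. By Lemma \ref{lem:ff}, $Z$ is a curve, and its image $Y\cap\Lambda$ has degree at most $r-1+m$. Therefore $Y$ has dimension $n+1$ and degree at most $h_j$.
\end{proof}

For a nondegenerate curve $C\subset\PP^r$ we take $R=\bigoplus_{j\geq0}H^0(C,\Oc_C(j))$, which is Cohen--Macaulay, and let $\Sigma$ be the space of linear forms. Its Hilbert polynomial gives
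\[
g(C)=\sum_{j\geq1}(j-1)h_j=\sum_{j\geq1}u_j,\qquad\text{and}\qquad u_1\leq d-r.
\]
Put $e=r-1+\alpha$, and consider the nondecreasing function
\[
f(u)=\max\left\{u-e,\ \left\lfloor\frac{u-r+2}{2}\right\rfloor,\ 0\right\}.
\]

\begin{Lemma}
\label{lem:pi}
Let $v_1,v_2,\ldots$ be nonnegative integers with $v_1\leq d-r$ and $\sum_jv_j>\pi_\alpha(d,r)$. Then there is $j\geq2$ such that $m=v_{j-1}-v_j-(r-1)$ satisfies $m<\alpha$ and $v_j\geq\max\{1,m+2\}$.
\end{Lemma}
\begin{proof}
One has $f(u)=u-e$ for $u\geq e+\alpha$, and also $f(\varepsilon+\alpha)=\mu\leq\alpha$ and $f(\mu)=0$. Since $d-r=(q-1)e+\varepsilon+\alpha$, the iterates of $f$ starting at $d-r$ are
\[
(q-1)e+\varepsilon+\alpha,\ \ldots,\ e+\varepsilon+\alpha,\ \varepsilon+\alpha,\ \mu,\ 0,\ \ldots.
\]
Their sum is $\pi_\alpha(d,r)$. Hence $v_j>f(v_{j-1})$ for some $j\geq2$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
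Apply Lemma \ref{lem:pi} to $v_j=u_j$. We obtain $2\leq j<s$ such that $m=h_j-(r-1)\leq\alpha-1$ and $u_j\geq m+2$. Since $r\geq10\alpha\geq10m+6$, Theorem \ref{thm:h} (a) gives a surface of degree at most $h_j\leq r-2+\alpha$ containing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Note that $r\geq4$ and $d\geq128r$. Assume that $C$ lies on no surface of degree less than $e$. We show that $g(C)\leq\pi_\alpha(d,r)$.

First, suppose that $C$ lies on a surface of degree $e'$ with $e\leq e'\leq2r-4$. Its generic hyperplane section contains $\Gamma$. By the Castelnuovo bound this section has arithmetic genus at most $e'-r+1<r$, so it is smooth at $\Gamma$. Its normalization is a model of genus $g<r$, and $S\subset\overline L(E)$ for a hyperplane divisor $E$ of degree $e'$. Put $v_j=d-|S^j|\geq u_j$, and let $i$ be the largest integer with $ie'<d$.

For $2\leq j\leq i$ we have $v_{j-1}-v_j\geq e'$. Indeed, otherwise $\delta(S,S^{j-1})\leq e'-r$, and \eqref{eq:faithful} and Lemma \ref{lem:ff} (2) would give $e'\leq e'-1$. Hence $S^i$ has codimension at most $e'-r+1<r$ in $\overline L(iE)$. By Lemma \ref{lem:third}, the space $(S^{i+1})^\perp$ has degree at most $2g-2+d-ie'<4r$.

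If $g(C)>\pi_\alpha(d,r)$, take $j$ and $m$ as in Lemma \ref{lem:pi}. Then $j>i$, so $V=(S^j)^\perp$ has degree less than $4r$. Since $SV\subset(S^{j-1})^\perp$, we have $0\leq\delta(S,V)\leq m$. Also $|V|\geq m+2$ and $r\geq m+3$. Now \eqref{eq:faithful} and Lemma \ref{lem:ff} (2) give $e'\leq r-1+m<e$, a contradiction.

Next, suppose that $C$ lies on no surface of degree at most $2r-4$. If $j\geq14$ and $u_j\geq10r$, then $h_0+\cdots+h_{j-1}\geq1+13(r-1)\geq10r$. Hence $h_j\geq2r-3$ by Theorem \ref{thm:h} (b). So the terms $u_j$ with $j\geq14$ and $u_j\geq10r$ have sum at most $d^2/(2(2r-3))$. The terms with $j\leq13$ have sum at most $13d$. There are at most $14$ positive terms less than $10r$, since consecutive ones differ by at least $r-1$. Therefore
\[
g(C)\leq\frac{d^2}{2(2r-3)}+15d.
\]
On the other hand, the iterates in the proof of Lemma \ref{lem:pi} show that
\[
\pi_\alpha(d,r)\geq\frac{(d-r)^2}{2e}\geq\frac{d^2}{2e}-d.
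\]
Thus $g(C)\leq\pi_\alpha(d,r)$ as soon as $d\geq32e(2r-3)/(r-\alpha-2)$, and this follows from our assumption on $d$.
\end{proof}

We close this section with two examples on the need for the hypotheses.

\begin{Example}
\label{ex}
(1) A smooth complete intersection of four quadrics in $\PP^5$ has degree $16$ and genus $17$, while $\pi_3(16,5)=15$. By B\'ezout's theorem, a surface of degree at most $6$ containing it would lie on all four quadrics. So Conjecture \ref{conj} fails for $r=5$ and $\alpha=r-2$.

(2) A general canonical curve in $\PP^r$ with $r\geq6$ has $h$-vector $(1,r-1,r-1,1)$ and is cut out by quadrics. As in (1), it lies on no surface of degree $r-1$. Here $m=0$ and $u_2=1$, so $u_j\geq m+2$ cannot be weakened to $u_j\geq m+1$ in Theorem \ref{thm:h} (a).
\end{Example}

\section{An application to lattice polytopes}
Let $\Pc\subset\RR^n$ be a full-dimensional lattice polytope. Its \textit{Ehrhart ring} $R$ has the lattice points of $j\Pc$ as a basis in degree $j$. It is a Cohen--Macaulay domain, and its $h$-vector is the \textit{$h^*$-vector} $(h^*_0,\ldots,h^*_s)$ of $\Pc$. The polytope is \textit{spanning} if its lattice points affinely generate $\ZZ^n$. This holds if and only if $R$ and $k[R_1]$ have the same field of fractions \cite{HKN}. We write $\Vol$ for the normalized volume.

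By \cite{Tsuchiya}, a spanning polytope is Castelnuovo exactly when $h^*_1=\cdots=h^*_{s-1}\geq h^*_s$. We show that a single coefficient close to $h^*_1$ already restricts the shape of $\Pc$.

\begin{Theorem}
\label{thm:application}
Let $\Pc\subset\RR^n$ be a full-dimensional spanning lattice polytope. Let $2\leq j<s$ and $m=h^*_j-h^*_1$. Assume that
\[
h^*_1\geq10m+5\qquad\text{and}\qquad h^*_{j+1}+\cdots+h^*_s\geq m+2.
\]
Then there are a full-dimensional lattice polytope $\Qc\subset\RR^{n+1}$ with $\Vol(\Qc)\leq h^*_j$ and an affine lattice projection which maps $\Qc$ onto $\Pc$ and $\Qc\cap\ZZ^{n+1}$ onto $\Pc\cap\ZZ^n$.
\end{Theorem}
\begin{proof}
Take $\Sigma=R_1$, so that $r=h^*_1+1$. Then Theorem \ref{thm:h} (a) applies, and we use the notation of its proof. The set $\Yc$ is defined by the binomials $x_{\mathbf a}y_{\mathbf b}-x_{\mathbf a'}y_{\mathbf b'}$, where $\mathbf a,\mathbf a'$ are lattice points of $\Pc$, $\mathbf b,\mathbf b'$ are lattice points of $(j-1)\Pc$, and $\mathbf a+\mathbf b=\mathbf a'+\mathbf b'$. Hence $\Yc$ meets the coordinate torus in a closed subgroup. The component $\Yc_1$ contains the identity, so it is the closure of the identity component of this subgroup.

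It follows that $Y$ is the closure of a torus of dimension $n+1$ which contains the torus of $X$. Fix a lattice point $\mathbf a_0$ of $\Pc$. The functions $x_{\mathbf a}/x_{\mathbf a_0}$ are characters $\widetilde{\mathbf a}\in\ZZ^{n+1}$ of this torus, and they generate its character lattice. Restriction to the torus of $X$ is a surjection $\ZZ^{n+1}\to\ZZ^n$ sending $\widetilde{\mathbf a}$ to $\mathbf a-\mathbf a_0$. Let $\Qc$ be the convex hull of the points $\widetilde{\mathbf a}$. Then $\Vol(\Qc)=\deg Y\leq h^*_j$, and this surjection followed by the translation by $\mathbf a_0$ is the required projection.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH}
E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris, Geometry of Algebraic Curves, Volume I, Springer (1985).

\bibitem{BCZ}
C. Bachoc, A. Couvreur and G. Z\'emor, Towards a function field version of Freiman's theorem, \textit{Algebr. Comb.} \textbf{1} (2018), 501--521.

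\bibitem{BSZ}
C. Bachoc, O. Serra and G. Z\'emor, An analogue of Vosper's theorem for extension fields, \textit{Math. Proc. Cambridge Philos. Soc.} \textbf{163} (2017), 423--452.

\bibitem{BS}
D. Bayer and M. Stillman, A criterion for detecting $m$-regularity, \textit{Invent. Math.} \textbf{87} (1987), 1--11.

\bibitem{Ciliberto}
C. Ciliberto, Hilbert functions of finite sets of points and the genus of a curve in a projective space, in: Space Curves, Lecture Notes in Math. \textbf{1266}, Springer (1987), 24--73.

\bibitem{CF}
R. E. Curto and L. A. Fialkow, Solution of the truncated complex moment problem for flat data, \textit{Mem. Amer. Math. Soc.} \textbf{119} (1996), no. 568.

\bibitem{EGH}
D. Eisenbud, M. Green and J. Harris, Higher Castelnuovo theory, \textit{Ast\'erisque} \textbf{218} (1993), 187--202.

\bibitem{FL}
W. Fulton and R. Lazarsfeld, Connectivity and its applications in algebraic geometry, in: Algebraic Geometry, Lecture Notes in Math. \textbf{862}, Springer (1981), 26--92.

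\bibitem{Green}
M. Green, Koszul cohomology and the geometry of projective varieties, \textit{J. Differential Geom.} \textbf{19} (1984), 125--171.

\bibitem{Hamidoune}
Y. O. Hamidoune, An isoperimetric method in additive theory, \textit{J. Algebra} \textbf{179} (1996), 622--630.

\bibitem{Harris80}
J. Harris, The genus of space curves, \textit{Math. Ann.} \textbf{249} (1980), 191--204.

\bibitem{Harris82}
J. Harris, Curves in Projective Space, with the collaboration of D. Eisenbud, S\'eminaire de Math\'ematiques Sup\'erieures \textbf{85}, Presses de l'Universit\'e de Montr\'eal (1982).

\bibitem{HKN}
J. Hofscheier, L. Katth\"an and B. Nill, Spanning lattice polytopes and the uniform position principle, arXiv:1711.09512.

\bibitem{MZ}
D. Mirandola and G. Z\'emor, Critical pairs for the product Singleton bound, \textit{IEEE Trans. Inform. Theory} \textbf{61} (2015), 4928--4937.

\bibitem{OpenAI}
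OpenAI, Commuting division-coefficient forms and the Artinian Eisenbud--Green--Harris conjecture, preprint (2026), github.com/openai/math.

\bibitem{Petrakiev}
I. Petrakiev, A step in Castelnuovo theory via Gr\"obner bases, \textit{J. Reine Angew. Math.} \textbf{619} (2008), 49--73.

\bibitem{Ruzsa}
I. Z. Ruzsa, Sum of sets in several dimensions, \textit{Combinatorica} \textbf{14} (1994), 485--490.

\bibitem{Tsuchiya}
A. Tsuchiya, Castelnuovo polytopes, arXiv:2010.13617.

\bibitem{Yanagawa}
K. Yanagawa, Castelnuovo's lemma and $h$-vectors of Cohen--Macaulay homogeneous domains, \textit{J. Pure Appl. Algebra} \textbf{105} (1995), 107--116.

\end{thebibliography}
\end{document}
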